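# Eventual regularity and convergence to equilibrium for the Cahn–Hilliard equation with degenerate mobility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of the Cahn–Hilliard equation with mobility $1-u^2$ and logarithmic potential. In every dimension and for data of any size, every Elliott–Garcke weak solution with square-integrable flux, other than a pure phase, becomes smooth and strictly separated from the pure phases in finite time. It then converges to a single equilibrium in every $C^k$ norm, at an algebraic rate. We also prove Lyapunov stability of local minimizers in the energy space, an $\varepsilon$-regularity theorem, and weak–strong uniqueness. The results hold for mobilities $(1-u^2)^n$ with $1\le n<3$.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge1$, be a smooth bounded connected domain with outer normal $\nu$. We study

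$$
u_t=\operatorname{div}(m(u)\nabla\mu),\qquad \mu=\mu(u)=-\Delta u+\Psi'(u),\qquad \partial_\nu u=m(u)\partial_\nu\mu=0\ \text{ on }\partial\Omega. \tag{1.1}
$$

The free energy is $E(u)=\int_\Omega\frac12|\nabla u|^2+\Psi(u)$. The physical model is

$$
m(s)=1-s^2,\qquad \Psi(s)=\tfrac\Theta2\big[(1+s)\ln(1+s)+(1-s)\ln(1-s)\big]-\tfrac{\Theta_0}2s^2,\qquad\Theta>0. \tag{1.2}
$$

### Previous results

For constant mobility, convergence to a single equilibrium is due to Rybka and Hoffmann [RH] for smooth potentials and to Abels and Wilke [AW] for singular ones. For variable mobility bounded away from zero, it is due to Conti, Galimberti, Gatti and Giorgini [CGGG] for $d=2$, and to Grasselli and Poiatti [GP] for $d=3$.

For such non-degenerate mobilities, Lyapunov stability of local minimizers among strong solutions was proved by Conti, Gatti, Giorgini and Schimperna [CGGS]. Garcke, Lv and Wu [GLW] proved it for the equation coupled to a fluid.

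For degenerate mobility, Elliott and Garcke [EG] constructed weak solutions in 1996; see also [Y, LMS]. In August 2026, Conti, Giorgini and Ricchi [CGR, §1.1] described existence as the only available result. They listed uniqueness, propagation of regularity and the characterization of the long-time dynamics as open problems. The recent paper [CGGGR] gives a new construction of these solutions and notes that only the bound $|u|\le1$ is known for them.

Separation or convergence is known for some different degenerate equations: the nonlocal second-order model [LP], equations with much stronger inverse-power singularities [SZ], and the thin-film equation without potential [BBD, DGG].

### Setting

Put $\rho(s)=1-s^2$. We make two assumptions, both satisfied by (1.2).

* **(H1)** $m=\rho^n m_0$, where $1\le n<3$ and $0<m_0\in C^\infty([-1,1])$.
* **(H2)** $\Psi\in C([-1,1])$ is real analytic in $(-1,1)$, $-C\le\Psi''\le C/\rho$, and $\Psi'(s)\to\pm\infty$ as $s\to\pm1$.

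Thus $m\in C^1([-1,1])$, and $b:=m\Psi''$ is bounded. Define $\Phi$ by $\Phi''=1/m$ and $\Phi(0)=\Phi'(0)=0$. It is bounded if $n<2$.

We write $\|\cdot\|$ and $\|\cdot\|_*$ for the norms of $L^2(\Omega)$ and $H^1(\Omega)'$, and $\operatorname{avg}_A$ for the average over $A$. Let $H^2_N=\{v\in H^2(\Omega):\partial_\nu v=0\}$.

**Definition** (after [EG]). A *weak solution* is a pair $(u,J)$ with $|u|\le1$ such that, for all $T<\infty$,

$$u\in L^2(0,T;H^2_N)\cap H^1(0,T;(H^1)'),\qquad J\in L^2(\Omega\times(0,T);\mathbb R^d),$$

and, for a.e. $t$,

$$\langle u_t,\phi\rangle=\int_\Omega J\cdot\nabla\phi\qquad\text{for all }\phi\in H^1,\tag{1.3}$$

$$\int_\Omega J\cdot\xi=-\int_\Omega\Delta u\,\operatorname{div}(m(u)\xi)-\int_\Omega b(u)\nabla u\cdot\xi\tag{1.4}$$

for all smooth $\xi$ with $\xi\cdot\nu=0$ on $\partial\Omega$.

A weak solution lies in $C([0,\infty);L^2)$, and we write $u_0=u(0)$. Its mean is conserved, its forward time translates are weak solutions, and

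$$\|u(t)-u(s)\|_*\le\int_s^t\|J\|.\tag{1.5}$$

The construction in [EG] covers the logarithmic potential with, for example, $n=1$ or $n=2$. It applies to all $u_0\in H^1$ with $|u_0|\le1$ and $\Phi(u_0)\in L^1$. By its energy estimate, lower semicontinuity and a diagonal argument, it gives a weak solution with

$$E(u(t))+\frac1{\max m}\int_0^t\|J\|^2\le E(u_0)\qquad\text{for all }t\ge0.\tag{1.6}$$

In particular $J\in L^2(\Omega\times(0,\infty))$. In [CGGGR] this last property is part of the definition.

An *equilibrium* is a function $\psi\in C^\infty(\overline\Omega)$ with $\max|\psi|<1$, $\partial_\nu\psi=0$ and $\mu(\psi)$ constant.

### New results

**Theorem A (long-time behaviour).** *Let $(u,J)$ be any weak solution with mean $M\in(-1,1)$ and $J\in L^2(\Omega\times(0,\infty))$. If $n\ge2$, assume also $\Phi(u_0)\in L^1$. Then there are $T<\infty$, $\gamma>0$ and an equilibrium $\psi_\infty$ with the following properties.*

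1. *$u\in C^\infty(\overline\Omega\times[T,\infty))$ and $|u|\le1-\delta_M$ there, where $\delta_M>0$ depends only on $\Psi$ and $M$.*
2. *$\|u(t)-\psi_\infty\|_{C^k(\overline\Omega)}\le C_k t^{-\gamma}$ for all $k$ and all $t\ge T$.*
3. *If $n<2$, then $u(t)$ is smooth with $|u(t)|\le1-\delta_M$ outside a set of times of measure at most $2+C\int_0^\infty\|J\|^2$, where $C=C(\Omega,m,\Psi,M)$.*

Theorem A does not assume an energy inequality or an entropy inequality.

Let $\mathcal V_M$ be the set of $v\in H^1$ with $|v|\le1$ and mean $M\in(-1,1)$.

**Theorem B (stability).** *Let $\psi$ be a local minimizer of $E$ on $\mathcal V_M$ in the $H^1$ topology. For each $\epsilon>0$ there is $\epsilon'>0$ with the following property. Every weak solution satisfying (1.6), with $u_0\in\mathcal V_M$ and $\|u_0-\psi\|_{H^1}\le\epsilon'$, obeys*

$$\sup_{t\ge0}\|u(t)-\psi\|_{H^1}\le\epsilon,$$

*and satisfies conclusions 1 and 2 of Theorem A with $T=2$.*

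For $d\ge2$, such initial data may equal $\pm1$ on open sets.

For $z_0=(x_0,t_0)$ with $x_0\in\overline\Omega$ and $t_0\ge r^4$, put $P_r(z_0)=(\overline\Omega\cap B_r(x_0))\times(t_0-r^4,t_0]$.

**Theorem C ($\varepsilon$-regularity).** *For $\delta\in(0,\frac12)$ there are $\varepsilon_0,r_1,C>0$ with the following property. Let $u$ be a weak solution, $r\le r_1$, and $\ell$ a number with $|\ell|\le1-2\delta$ and*

$$\operatorname{avg}_{P_r(z_0)}|u-\ell|^2\le\varepsilon_0^2.$$

*Then on $P_{r/6}(z_0)$ we have $|u|\le1-\delta$ and*

$$|u(x,t)-u(x',t')|\le Cr^{-1/2}\big(|x-x'|^{1/2}+|t-t'|^{1/8}\big).$$

**Theorem D (weak–strong uniqueness).** *Let $v\in C^\infty(\overline\Omega\times[0,T])$ solve (1.1) with $\max|v|<1$. Every weak solution with $u_0=v(0)$ equals $v$ on $[0,T]$.*

The blow-up of $\Psi'$ is needed for separation. For $\Psi=-s^2/2$ and $\Omega=(-2,2)$, the function equal to $\sin x$ on $|x|\le\pi/2$ and to $\operatorname{sgn}x$ elsewhere is a stationary weak solution. We do not treat $n\ge3$, nor uniqueness for general data.

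### Method

Of the two mechanisms of [GLW], the first has an analogue here, and we adapt the second.

The first justifies a balance law for weak solutions by cutting off near the boundary and removing the cut-off with a Hardy inequality. We use a similar cut-off at the boundary $u=\pm1$ of the *state space*. This gives local entropy inequalities for every weak solution and a classification of stationary states.

The second combines the energy identity with the Łojasiewicz–Simon inequality [Si]. A small energy drop then keeps the solution in a region where regularity can be renewed. Here Theorem C supplies the renewal, and it only requires closeness in a weak norm.

We also use the $\alpha$-entropies of thin-film theory [BBD, DGG] and the blow-up method of partial regularity theory [GG].

## 2. Entropy identities

Let $\mathcal K=\{v\in H^2_N:|v|\le1\}$. For $v\in\mathcal K$, both $\nabla v$ and $D^2v$ vanish a.e. on $\{|v|=1\}$. Any product containing one of them is understood to be zero there.

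The Neumann heat flow approximates $v$ by smooth elements of $\mathcal K$ in $H^2$. By the Gagliardo–Nirenberg inequality it does so in $W^{1,4}$ too. Since $\Delta u\,\nabla u\in L^{4/3}(\Omega)$, identity (1.4) extends by density to tangential fields $\xi\in H^1\cap L^4$.

The following Hardy-type inequality is a variant of one of Lions and Villani [LV].

**Lemma 1.** *For $v\in\mathcal K$, $\ \big\||\nabla v|^2/\rho(v)\big\|\le C\|D^2v\|$.*

*Proof.* Let $v$ be smooth, $\lambda>1$ and $g(s)=s/(\lambda-s^2)$. Then $g'\ge(\lambda-s^2)^{-2}$. Integrating $\operatorname{div}(g(v)|\nabla v|^2\nabla v)$ gives

$$\int\frac{|\nabla v|^4}{(\lambda-v^2)^2}\le C\int\frac{|\nabla v|^2}{\lambda-v^2}|D^2v|.$$

Apply Cauchy–Schwarz, pass to general $v$, and let $\lambda\downarrow1$. ∎

Fix a smooth $\zeta:[0,\infty)\to[0,1]$ that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Set $\zeta_j(s)=\zeta(j\rho(s))$. Near any given point of $(-1,1)$ we have $\zeta_j=1$ for large $j$, and

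$$\zeta_j\in C_c^\infty(-1,1),\qquad|\zeta_j'|\le C/\rho,\qquad|\zeta_j''|\le C/\rho^2.\tag{2.1}$$

Let $G''\in C_c^\infty(-1,1)$, and put $k=mG''$ and $h=mG'$. Let $\omega(x,t)$ be smooth with $\partial_\nu\omega=0$. Use the chain rule in $L^2(H^1)\cap H^1((H^1)')$, take $\phi=\omega G'(u)$ in (1.3), and take $\xi=\nabla\phi$ in (1.4). This gives

$$
\begin{aligned}
\frac{d}{dt}\int\omega G&+\int\omega\,\Delta u\operatorname{div}(k\nabla u)+\int\omega k\Psi''|\nabla u|^2\\
&=\int\omega_tG-\int\Delta u\big[(k+h')\nabla u\cdot\nabla\omega+h\Delta\omega\big]-\int h\Psi''\nabla u\cdot\nabla\omega ,
\end{aligned}\tag{2.2}
$$

where $G,k,h,h',\Psi''$ are evaluated at $u$.

**Lemma 2.** *Every weak solution satisfies $\int_0^T\|\Delta u\|^2\le2\int_\Omega\Phi(u_0)+CT$.*

*Proof.* In (2.2) take $\omega=1$, $G''=\zeta_j/m$ and $G(0)=G'(0)=0$. Since $0\le G\le\Phi$,

$$\int_0^T\!\!\int\big(\zeta_j(u)|\Delta u|^2+\zeta_j'(u)|\nabla u|^2\Delta u\big)\le\int\Phi(u_0)+C\int_0^T\|\nabla u\|^2 .$$

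The term containing $\zeta_j'$ tends to zero by (2.1), Lemma 1 and dominated convergence. Conclude using $\|\nabla u\|^2\le|\Omega|^{1/2}\|\Delta u\|$. ∎

## 3. States with small flux

A priori, a state with zero flux could touch $\pm1$ and have different chemical potentials in different regions. The next lemma excludes this, without assuming that the state is continuous.

**Lemma 3.** *Let $|M|<1$.*

(a) *Let $v_i\in\mathcal K$ be bounded in $H^2$, have mean $M$, and satisfy (1.4) with fluxes $J_i\to0$ in $L^2$. Then a subsequence converges in $H^1$ to an equilibrium.*

(b) *There is $\delta_M\in(0,\frac12)$, depending only on $\Psi$ and $M$, such that every equilibrium of mean $M$ satisfies $|\psi|\le1-2\delta_M$.*

*Proof.* (a) Along a subsequence, $v_i\to\psi\in\mathcal K$ weakly in $H^2$, strongly in $H^1$ and a.e. Then $m(v_i)\to m(\psi)$ in $H^1$. Also $b(v_i)\nabla v_i\to b(\psi)\nabla\psi$ in $L^2$, because $b$ is bounded and $\nabla\psi=0$ a.e. on $\{|\psi|=1\}$. Hence $\psi$ satisfies (1.4) with $J=0$.

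The set $U=\{|\psi|<1\}$ has positive measure, since otherwise $\psi$ would be the constant $1$ or $-1$. Put $\mu=-\Delta\psi+\Psi'(\psi)$ on $U$ and $\mu=0$ elsewhere. Fix $0\le\beta\in C_c^1(\mathbb R)$.

*Step 1.* Let $0\le f\in C_c^\infty(-1,1)$ and $F=f(\psi)$. We claim that

$$\nabla\big(F\beta(\mu)\big)=\beta(\mu)\nabla F.\tag{3.1}$$

In (1.4) take $\xi=(f/m)(\psi)\,\xi_0$ with $\xi_0\in C_c^\infty(\Omega;\mathbb R^d)$. Using $f\Psi''=(f\Psi')'-f'\Psi'$, we obtain $\nabla(F\mu)=\mu\nabla F\in L^1$.

For $\lambda>0$ let $\mu_\lambda=F\mu/(F+\lambda)$. It lies in $W^{1,1}$, with $\nabla\mu_\lambda=\lambda\mu\nabla F/(F+\lambda)^2$. Therefore

$$\nabla\big(F\beta(\mu_\lambda)\big)=\beta(\mu_\lambda)\nabla F+\beta'(\mu_\lambda)\frac{\lambda F}{(F+\lambda)^2}\,\mu\nabla F .$$

Since $\nabla F=0$ a.e. on $\{F=0\}$, dominated convergence as $\lambda\to0$ gives (3.1).

*Step 2.* Choose $0\le f_1\in C_c^\infty(-1,1)$ equal to $1$ near $\operatorname{supp}f$. By (3.1), $g=f_1(\psi)\beta(\mu)$ lies in $H^1$, and $\nabla g\cdot\nabla F=0$. Since $F\in H^2_N$, for $\phi\in C^\infty(\overline\Omega)$ we get

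$$\int\nabla\big(F\beta(\mu)\big)\cdot\nabla\phi=\int\nabla F\cdot\nabla(g\phi)=-\int\beta(\mu)\,\Delta F\,\phi .$$

Take $f=\zeta_j\rho$, so that $|f'|\le C$ and $|f''|\le C/\rho$. By Lemma 1 and dominated convergence, $F\to\rho(\psi)$ in $H^2$ as $j\to\infty$. Thus $y=\rho(\psi)\beta(\mu)\in H^1$ is a weak Neumann solution of

$$-\Delta y=2\beta(\mu)\big(|\nabla\psi|^2+\psi(\Psi'(\psi)-\mu)\big)\mathbf 1_U .$$

By (H2), $s(\Psi'(s)-\lambda)\ge-C\rho(s)$ for $|s|<1$ and $\lambda\in\operatorname{supp}\beta$. Hence $y\ge0$ and $-\Delta y+Cy\ge0$.

The Neumann heat kernel at time $1$ is bounded below by a positive constant. Therefore

$$y\ge e^{-C}e^{\Delta}y\ge c\int_\Omega y\quad\text{a.e., with }c>0.$$

*Step 3.* Let $\lambda_0$ lie in the essential range of $\mu|_U$, and choose $\beta$ with $\beta(\lambda_0)>0$. Then $y\not\equiv0$, so $\operatorname{ess\,inf}y>0$. It follows that $\rho(\psi)$ is bounded below and that $\mu\in\operatorname{supp}\beta$ a.e.

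Shrinking the support of $\beta$ gives $\mu\equiv\lambda_0$. By elliptic regularity, $\psi$ is an equilibrium.

(b) Testing the equation with $\psi-M$ gives $\int\Psi'(\psi)(\psi-M)\le0$. We also have $|\Psi'(s)|\le C\Psi'(s)(s-M)+C$. So the constant $\mu=\operatorname{avg}_\Omega\Psi'(\psi)$ satisfies $|\mu|\le C(\Psi,M)$.

At a maximum point, $\Delta\psi\le0$. This holds on the boundary too, because $\partial_\nu\psi=0$. Hence $\Psi'(\max\psi)\le\mu$, and likewise $\Psi'(\min\psi)\ge\mu$. Now use (H2). ∎

## 4. A Caccioppoli inequality

### Reflection at the boundary

Fix a small $r_0\le1$ such that $\sigma(x+s\nu(x))=x-s\nu(x)$, for $x\in\partial\Omega$ and $|s|<2r_0$, defines a smooth involution. Extend functions $f$ on $\Omega$ across the boundary by $\tilde f=f\circ\sigma$.

Let $x_0\in\overline\Omega$, $r\le r_0$ and $\phi\in C_c^\infty(B_r(x_0))$. On $\overline\Omega$ put $\phi^\sharp=\phi+\phi\circ\sigma$, where the second term is zero away from the boundary. Then $\phi^\sharp$ is smooth and $\partial_\nu\phi^\sharp=0$.

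The matrix $D\sigma$ is orthogonal on $\partial\Omega$, so it is orthogonal up to $O(r)$ within distance $r$ of $\partial\Omega$. A change of variables gives

$$\int_\Omega f\phi^\sharp=\int_{B_r}\tilde f\,\phi\,\jmath ,\tag{4.1}$$

where $\jmath=1$ in $\Omega$ and $\jmath=|\det D\sigma|$ outside. The function $\jmath$ is Lipschitz and equals $1+O(r)$ on $B_r$.

If $|D^l\phi|\le r^{-l}$ for $l\le3$, the chain rule likewise gives

$$\Big|\int_\Omega\nabla f\cdot\nabla\Delta\phi^\sharp-\int_{B_r}\nabla\tilde f\cdot\nabla\Delta\phi\Big|\le Cr^{-2}\int_{B_r}|\nabla\tilde f|.\tag{4.2}$$

We write $Q_r(z_0)=B_r(x_0)\times(t_0-r^4,t_0)$, always with $x_0\in\overline\Omega$ and $t_0\ge r^4$.

### The inequality

Define

$$\kappa=\rho^{n/3},\qquad W=\rho^{(n-2)/4},\qquad S=\sqrt{\kappa(u)}\,|D^2u|,\qquad V=\frac{\sqrt{\kappa(u)}}{\rho(u)}|\nabla u|^2 .$$

By Lemma 1, $S$ and $V$ are square integrable on $\Omega\times(0,T)$. Comparing exponents gives

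$$|\nabla u|^2\le V,\qquad W(u)|\nabla u|=\sqrt{\kappa(u)}\,V^{1/2},\qquad\kappa+|m'|\le CW,\qquad\rho W\le\sqrt\kappa .\tag{4.3}$$

Since $\alpha=n/3\in(0,1)$, we also have

$$-\kappa''=2\alpha\rho^{\alpha-1}+4\alpha(1-\alpha)s^2\rho^{\alpha-2}\ge c\,\kappa/\rho^2.\tag{4.4}$$

**Lemma 4.** *Let $|\ell|\le1-\delta$ and $r\le r_0$. Let $\eta(x,t)$ be smooth, with $0\le\eta\le2$, $\partial_\nu\eta=0$ and $r|\nabla\eta|+r^2|D^2\eta|+r^4|\eta_t|\le C_0$. Then every weak solution satisfies, for $0\le t_1<t_2$,*

$$
\begin{aligned}
\int\eta^4|u-\ell|^2\Big|_{t_2}&+\int_{t_1}^{t_2}\!\!\int\big(\eta^4S^2+r^{-2}\eta^2V\big)\\
&\le C\int\eta^4|u-\ell|^2\Big|_{t_1}+\frac C{r^4}\int_{t_1}^{t_2}\!\!\int_{\{\eta>0\}}|u-\ell|^2 ,
\end{aligned}\tag{4.5}
$$

*with $C=C(\delta,C_0,\Omega,m,\Psi)$. In particular,*

$$\operatorname{avg}_{Q_{r/2}}\big(r^4\tilde S^2+r^2\tilde V\big)\le C\operatorname{avg}_{Q_r}|\tilde u-\ell|^2.\tag{4.6}$$

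*Proof. Step 1: the entropy.* Let $G''=\kappa/m$ with $G(\ell)=G'(\ell)=0$. Here $G''$ is comparable to $\rho^{-2n/3}$. We have $2n/3<2$ and $(3n-2)/4>\max\{0,2n/3-1\}$. Hence

$$c|s-\ell|^2\le G(s)\le C|s-\ell|^2,\qquad|G'(s)|\le C|s-\ell|\,\rho^{-(3n-2)/4}.$$

Let $G_j''=\zeta_jG''$ with $G_j(\ell)=G_j'(\ell)=0$, and put $k_j=\zeta_j\kappa$ and $h_j=mG_j'$. Then $0\le G_j\le G$, $G_j\to G$ and $|G_j'|\le|G'|$. Uniformly in $j$,

$$|k_j^{(l)}|\le C\kappa\rho^{-l}\ \ (l\le2),\qquad|h_j|\le C|s-\ell|\,\rho W,\qquad|h_j'|\le CW.\tag{4.7}$$

*Step 2: coercivity.* For smooth $v\in\mathcal K$ and $0\le k\in C_c^\infty(-1,1)$, direct differentiation gives the identity of [DGG]:

$$3\Delta v\operatorname{div}(k\nabla v)=k|\Delta v|^2+2k|D^2v|^2-k''|\nabla v|^4+\operatorname{div}Z,$$

$$Z=k'|\nabla v|^2\nabla v+2k\,(\Delta v\,\nabla v-D^2v\,\nabla v).$$

Extend $\nu$ smoothly to $\overline\Omega$. Differentiating $\partial_\nu v=0$ tangentially shows that $Z$ has the same normal trace as $Z_0=2k\,(\nabla v\cdot D\nu\,\nabla v)\,\nu$. Thus

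$$\int\omega\operatorname{div}Z=\int\omega\operatorname{div}Z_0-\int\nabla\omega\cdot(Z-Z_0).$$

For $\omega\ge0$ we conclude that

$$
\begin{aligned}
3\int\omega\Delta v\operatorname{div}(k\nabla v)\ge{}&\int\omega\big(2k|D^2v|^2-k''|\nabla v|^4\big)\\
&-C\int(\omega+|\nabla\omega|)\,|\nabla v|\,\big(k|\nabla v|+k|D^2v|+|k'||\nabla v|^2\big).
\end{aligned}\tag{4.8}
$$

By approximation, this holds for all $v\in\mathcal K$.

*Step 3: removing the cut-off.* Use (2.2) and (4.8) with $G_j$, $k_j$ and $\omega=\eta^4$. By (4.3), (4.7) and $|\Psi''|\le C/\rho$, the integrand on the right of (2.2) is at most

$$C\Big(r^{-4}|u-\ell|^2\mathbf 1_{\{\eta>0\}}+r^{-1}\eta^3SV^{1/2}+r^{-2}\eta^2S|u-\ell|+r^{-1}\eta^3|u-\ell|V^{1/2}\Big).$$

The error integrand in (4.8) is at most $Cr^{-1}\eta^3V^{1/2}(V^{1/2}+S+V)$. Also $\omega k_j\Psi''|\nabla u|^2\ge-C\eta^4V$.

Integrate in time and let $j\to\infty$. Dominated convergence applies because $|k_j''||\nabla u|^4\le CV^2$. Put $R(t)=r^{-4}\int_{\{\eta>0\}}|u-\ell|^2$. Then (4.4) and Young's inequality give

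$$\Big[\int\eta^4G(u)\Big]_{t_1}^{t_2}+c\int_{t_1}^{t_2}\!\!\int\eta^4(S^2+V^2)\le Cr^{-2}\int_{t_1}^{t_2}\!\!\int\eta^2V+C\int_{t_1}^{t_2}R.\tag{4.9}$$

*Step 4: interpolation.* Let $f(s)=(s-\ell)\rho(s)$. Then $f'\ge\delta/4$ when $|s-\ell|\le\delta/4$. Treating this range and its complement separately, we find constants with

$$V\le C_1f'(u)|\nabla u|^2+C_2|u-\ell|V.$$

Multiply by $\eta^2$ and integrate the first term on the right by parts. Since $\rho\le\sqrt\kappa$,

$$\int\eta^2V\le C\int\eta^2|u-\ell|(S+V)+Cr^{-1}\int\eta|u-\ell|V^{1/2}.$$

Hence, for every $\epsilon>0$,

$$r^{-2}\int\eta^2V\le\epsilon\int\eta^4(S^2+V^2)+C_\epsilon R.$$

Together with (4.9), this proves (4.5).

For (4.6), take $\eta=\phi^\sharp$, where $\phi$ is a standard cut-off equal to $1$ on $Q_{r/2}$ and vanishing near the parabolic boundary of $Q_r$. ∎

Taking $\ell=0$ and $r=r_0$ in (4.6), a finite covering gives

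$$\int_{t-1}^t\|u\|_{H^1}^2\le C\qquad(t\ge2),\tag{4.10}$$

with $C$ independent of the weak solution.

## 5. Proof of Theorem C

Put $\ell(z,r)=\operatorname{avg}_{Q_r(z)}\tilde u$, and define the excess by

$$\operatorname{ex}(z,r)^2=\operatorname{avg}_{Q_r(z)}|\tilde u-\ell(z,r)|^2.$$

**Lemma 5.** *For each $\delta\in(0,1)$ there are $\tau\in(0,\frac14)$, $\varepsilon_1>0$ and $r_1\in(0,r_0]$ with the following property. If $r\le r_1$, $|\ell(z,r)|\le1-\delta$ and $\operatorname{ex}(z,r)\le\varepsilon_1$, then*

$$\operatorname{ex}(z,\tau r)\le\tau^{1/2}\operatorname{ex}(z,r).$$

*Proof.* Suppose $w_s+m(\ell)\Delta^2w=0$ in the standard cylinder $Q_{1/2}$, with $|\ell|\le1-\delta$ and $\int_{Q_{1/2}}w^2\le|Q_1|$. By interior estimates, $w$ is Lipschitz on $Q_{1/4}$ with constant $C(\delta)$. Fix $\tau$ so that every such $w$ has oscillation at most $\frac12\tau^{1/2}$ on $Q_\tau$.

Suppose the lemma fails for this $\tau$. Then there are solutions $u_i$, centres $(x_i,t_i)$, radii $r_i\to0$, means $\ell_i\to\ell$ and excesses $0<\epsilon_i\to0$ that violate the conclusion. Set

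$$w_i(y,s)=\epsilon_i^{-1}\big(\tilde u_i(x_i+r_iy,\,t_i+r_i^4s)-\ell_i\big),\qquad\jmath_i(y)=\jmath(x_i+r_iy).$$

Then $\operatorname{avg}_{Q_1}w_i^2=1$ and $\jmath_i\to1$ in $W^{1,\infty}$. By (4.6), $\nabla w_i$ is bounded in $L^2(Q_{1/2})$.

Let $\phi$ be smooth with $\partial_\nu\phi=0$. Equations (1.3), (1.4) and one integration by parts give

$$\frac d{dt}\int u\phi=\int m\,\nabla u\cdot\nabla\Delta\phi+\int m'|\nabla u|^2\Delta\phi-\int(m'\Delta u+b)\,\nabla u\cdot\nabla\phi .$$

Apply this to $u_i$ with $\phi=[\varphi((\cdot-x_i)/r_i)]^\sharp$, where $\varphi\in C_c^\infty(B_{1/2})$. By (4.3), $|m'\Delta u\,\nabla u|\le CSV^{1/2}$. Using (4.1), (4.2) and the Lipschitz continuity of $m$, we obtain

$$\Big|\frac d{ds}\int\jmath_iw_i\varphi-m(\ell_i)\int\nabla w_i\cdot\nabla\Delta\varphi\Big|\le g_i(s)\,\|\varphi\|_{C^3},\tag{5.1}$$

where

$$\|g_i\|_{L^1(-1/16,0)}\le\frac C{\epsilon_i}\operatorname{avg}_{Q_{r_i/2}}\Big(r_i|\tilde u_i-\ell_i|\tilde V_i^{1/2}+r_i^2\tilde V_i+r_i^3\tilde S_i\tilde V_i^{1/2}+r_i^2\tilde V_i^{1/2}\Big).$$

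By (4.6) and Cauchy–Schwarz, this is at most $C(\epsilon_i+r_i)$, which tends to zero.

So $\jmath_iw_i$ is bounded in $L^2(H^1(B_{1/2}))$, and its time derivative is bounded in $L^1(H^{-N}(B_{1/2}))$ for large $N$. By the Aubin–Lions–Simon lemma [S, Corollary 4], a subsequence of $w_i$ converges strongly in $L^2(Q_{1/2})$ to some $w$.

By (5.1), $w_s+m(\ell)\Delta^2w=0$. By strong convergence, the excess of $w$ on $Q_\tau$ is at least $\tau^{1/2}$. This contradicts the choice of $\tau$. ∎

*Proof of Theorem C.* The reflection maps $B_{r/3}(x_0)\setminus\Omega$ into $\overline\Omega\cap B_r(x_0)$. Hence every $z\in P_{r/6}(z_0)$ satisfies

$$\operatorname{ex}(z,r/6)+|\ell(z,r/6)-\ell|\le C\varepsilon_0 .$$

Put $\varrho_i=\tau^ir/6$. We always have

$$|\ell(z,\varrho_{i+1})-\ell(z,\varrho_i)|\le\tau^{-(d+4)/2}\operatorname{ex}(z,\varrho_i).$$

For small $\varepsilon_0$, induction with Lemma 5 therefore gives

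$$\operatorname{ex}(z,\varrho_i)\le C\varepsilon_0\tau^{i/2},\qquad|\ell(z,\varrho_i)-\ell|\le C'\varepsilon_0\le\delta\qquad\text{for all }i.$$

Campanato's criterion, for the metric $|x-x'|+|t-t'|^{1/4}$, gives the Hölder estimate. The bound on the means gives $|u|\le1-\delta$. Since $u\in C([0,\infty);L^2)$, these statements hold on every time slice. ∎

## 6. Smoothness

We use two classical facts about the linear problem

$$w_t+a\Delta^2w=f,\qquad\partial_\nu w=\partial_\nu\Delta w=0,$$

with zero initial data on a bounded time interval, where $a$ is continuous and positive on the closed cylinder.

* For $1<p,q<\infty$ and $f\in L^p(L^q)$, there is a unique solution in $L^p(W^{4,q})\cap W^{1,p}(L^q)$, with the corresponding estimate [DHP].
* If the coefficients and $f$ are Hölder continuous and $f$ vanishes near the initial time, the Schauder estimates hold. The same is true with lower-order terms and in higher Hölder classes [So].

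**Lemma 6.** *Suppose a weak solution is Hölder continuous on $\overline\Omega\times[t_1,t_2]$, with $|u|\le1-\delta$ there. Then it is smooth on $\overline\Omega\times[t',t_2]$ for each $t'>t_1$. Its $C^k$ norms there are bounded in terms of $k$, $\delta$, the lengths of the intervals, the Hölder norm and $\int_{t_1}^{t_2}\|J\|^2$.*

*Proof.* Put $a=m(u)$. Taking $\xi=\xi_0/a$ in (1.4) gives

$$J=a\nabla\Delta u-b(u)\nabla u,\qquad u\in L^2(t_1,t_2;H^3).\tag{6.1}$$

This uses only the bound $|u|\le1-\delta$. Define

$$X_q=(W^{1,q'})',\qquad Y_q=\{w\in W^{3,q}:\partial_\nu w=0\},\qquad\mathbb E_q=L^2(Y_q)\cap H^1(X_q),$$

and $\langle L_aw,\phi\rangle=-\int a\nabla\Delta w\cdot\nabla\phi$. Thus $u\in\mathbb E_2$. In each step below we move the initial time slightly forward.

*Step 1: $u\in\mathbb E_q$ for all $q<\infty$.* Let $\Delta_N$ be the Neumann Laplacian. The operator $(1-\Delta_N)^{1/2}$ commutes with $\Delta_N^2$. It maps $L^q$ isomorphically onto $X_q$, and the $L^q$-domain of $\Delta_N^2$ onto $Y_q$ [Se].

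Hence, for a constant $a_0>0$, the operator $\partial_t+L_{a_0}$ is an isomorphism from the functions in $\mathbb E_q$ with zero initial value onto $L^2(X_q)$. By a Neumann series, so is $\partial_t+L_{\hat a}$ whenever $\|\hat a-a_0\|_\infty$ is small.

Suppose $u\in\mathbb E_q$ and $0<1/q-1/\hat q\le1/(2d)$, with $\hat q<\infty$. Let $\chi(x,t)$ be a cut-off with small support and $\partial_\nu\chi=0$, vanishing initially. Let $a_0$ be a value of $a$ on its support. Put $\hat a=a$ on that support and $\hat a=a_0$ elsewhere. Then

$$\langle(\partial_t+L_{\hat a})(\chi u),\phi\rangle=\int(\chi_tu+J\cdot\nabla\chi)\,\phi+\int F\cdot\nabla\phi,\qquad|F|\le C(1+|\nabla u|+|D^2u|).$$

By Sobolev embedding, the right side lies in $L^2(X_{\hat q})$. Solvability in $\mathbb E_{\hat q}$ and uniqueness in $\mathbb E_q$ give $\chi u\in\mathbb E_{\hat q}$. A partition of unity built from functions $\phi^\sharp$ gives $u\in\mathbb E_{\hat q}$. Now iterate.

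*Step 2.* For $q\ge2$, the trace space $(X_q,Y_q)_{1/2,2}$ embeds in $B^1_{q,2}\subset W^{1,q}$. Thus $u\in L^\infty(W^{1,q})$ for all $q<\infty$.

Let $\chi(t)$ vanish near the initial time. Then $w=\chi u$ is a solution in $\mathbb E_2$ of the linear problem

$$w_t+\operatorname{div}\big(a\nabla\Delta w-b(u)\nabla w\big)=\chi'u,\qquad\partial_\nu w=\partial_\nu\Delta w=0,$$

with zero initial value. It is the only one, as testing with $w-\Delta w$ shows.

In non-divergence form, the lower-order terms have $L^q$ norm at most

$$C\|w\|_{C^3}\le\epsilon\|w\|_{W^{4,q}}+C_\epsilon\|w\|_{L^q}\qquad(q>d).$$

By perturbation, the problem has a solution in $L^q(W^{4,q})\cap W^{1,q}(L^q)$, and this solution must be $\chi u$.

For $q>d+4$, it follows that $u$ and its spatial derivatives up to order three are Hölder continuous. The coefficients depend only on $u$ and $\nabla u$, so repeated Schauder estimates finish the proof. ∎

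**Proposition 7.** *Let $\psi$ be an equilibrium of mean $M$. There are $\varepsilon_\psi>0$ and constants $C_k$ with the following property. Suppose that $t\ge2$ and that a weak solution satisfies*

$$\sup_{[t-1,t]}\|u-\psi\|_*\le\varepsilon_\psi,\qquad\int_{t-1}^t\|J\|^2\le1.$$

*Then on $\overline\Omega\times[t-\frac14,t]$ it is smooth, $|u|\le1-\delta_M$, and $\|u\|_{C^k}\le C_k$.*

*Proof.* By (4.10) and $\|f\|^2\le\|f\|_*\|f\|_{H^1}$, we have $\int_{t-1}^t\|u-\psi\|^2\le C\varepsilon_\psi$. So for $x_0\in\overline\Omega$, $t_0\in[t-\frac12,t]$ and small $r$,

$$\operatorname{avg}_{P_r(x_0,t_0)}|u-\psi(x_0)|^2\le Cr^2+C\varepsilon_\psi r^{-d-4}.$$

Choose first $r$ and then $\varepsilon_\psi$ small. Apply Lemma 3(b), Theorem C and Lemma 6. ∎

## 7. Trapping near an equilibrium

We include Simon's argument [Si] for the gradient inequality, since we need it in every dimension.

**Lemma 8.** *For each equilibrium $\psi$ there are $\theta\in(0,\frac12)$ and $C$ such that*

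$$|E(v)-E(\psi)|^{1-\theta}\le C\|\nabla\mu(v)\|$$

*for all smooth $v$ that have the mean of $\psi$, satisfy $\partial_\nu v=0$, and are close enough to $\psi$ in $C^2$.*

*Proof.* Fix $p>\max\{d,2\}$. Let $\mathcal X$ consist of the mean-zero functions in $W^{2,p}$ with zero normal derivative, and $\mathcal Y$ of the mean-zero functions in $L^p$. The map

$$\mathcal M(w)=\mu(\psi+w)-\operatorname{avg}_\Omega\mu(\psi+w)$$

is analytic from a neighbourhood of $0\in\mathcal X$ to $\mathcal Y$. Its derivative $L$ at $0$ is symmetric and Fredholm of index zero.

Let $\Pi$ be the $L^2$-projection onto $\ker L$. Then $L+\Pi$ is invertible, both for the exponent $p$ and for the exponent $2$. So $\mathcal N=\mathcal M+\Pi$ has a local analytic inverse. Since $\Psi''(\psi+w)-\Psi''(\psi)$ is uniformly small, near $0$ we have

$$\|w_1-w_2\|_{H^2}\le C\|\mathcal Nw_1-\mathcal Nw_2\|,\qquad\|\mathcal Mw_1-\mathcal Mw_2\|\le C\|w_1-w_2\|_{H^2}.$$

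Let $w=v-\psi$ and $\hat w=\mathcal N^{-1}\Pi w$. Then $\|w-\hat w\|_{H^2}\le C\|\mathcal Mw\|$, and $\|\mathcal M\|\le C\|\mathcal Mw\|$ on the segment from $w$ to $\hat w$. Hence

$$|E(\psi+w)-E(\psi+\hat w)|\le C\|\mathcal Mw\|^2.$$

The function $\Gamma=E(\psi+\mathcal N^{-1}(\cdot))$ is analytic near $0$ in the finite-dimensional space $\ker L$. The classical Łojasiewicz inequality gives $\theta\in(0,\frac12)$ with

$$|E(\psi+\hat w)-E(\psi)|^{1-\theta}\le C|\nabla\Gamma(\Pi w)|\le C\|\mathcal M\hat w\|\le C\|\mathcal Mw\|.$$

Combine the two estimates and use Poincaré's inequality. ∎

**Proposition 9.** *For each equilibrium $\psi$ of mean $M$ there are $\varepsilon,\theta,C_*>0$ with the following property. Let a weak solution of mean $M$ satisfy*

$$\sup_{[0,T]}\|u-\psi\|_*\le\varepsilon,\qquad D_T:=\int_0^T\|J\|^2\le1.\tag{7.1}$$

*Then*

$$\int_0^T\|J\|\le C_*D_T^\theta.\tag{7.2}$$

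*If (7.1) holds for all $T$, then conclusions 1 and 2 of Theorem A hold from time $2$ on.*

*Proof.* The interval $[0,\min\{2,T\}]$ contributes at most $\sqrt{2D_T}\le\sqrt2D_T^\theta$ to (7.2). So let $T>2$ and $\varepsilon\le\varepsilon_\psi$.

By Proposition 7, $u$ is smooth on $[2,T]$, with $|u|\le1-\delta_M$ and uniform $C^k$ bounds. By interpolation, Lemma 8 applies to $u(t)$ if $\varepsilon$ is small.

Put $e(t)=E(u(t))-E(\psi)$. On $[2,T]$ we have $J=-m(u)\nabla\mu$ and the energy identity $-e'=\int|J|^2/m(u)$. Therefore

$$c\|J\|^2\le-e'\le C\|J\|^2,\qquad|e|^{1-\theta}\le C\|J\|.\tag{7.3}$$

Where $e\ne0$, this gives

$$-\frac d{dt}\big(\operatorname{sgn}(e)|e|^\theta\big)\ge c\|J\|.\tag{7.4}$$

Since $e$ is monotone, its zero set is an interval, and $J=0$ a.e. on it. The function $\operatorname{sgn}(s)|s|^\theta$ is $\theta$-Hölder. Hence

$$\int_2^T\|J\|\le C\big(e(2)-e(T)\big)^\theta\le CD_T^\theta,$$

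which proves (7.2).

Now suppose (7.1) holds for all $T$. Then $\int_0^\infty\|J\|<\infty$. By (1.5) and the $C^k$ bounds, $u(t)$ converges in every $C^k$ to some $\psi_\infty$. Since $J\to0$ along a sequence of times, $\psi_\infty$ is an equilibrium and $e(t)\downarrow0$.

By (7.3), $e'\le-ce^{2-2\theta}$, so $e(t)\le Ct^{-1/(1-2\theta)}$. Then (7.4) gives

$$\|u(t)-\psi_\infty\|_*\le Ce(t)^\theta\le Ct^{-\theta/(1-2\theta)}.$$

Interpolation with the higher $C^k$ bounds gives conclusion 2 with $\gamma=\theta/(2-4\theta)$. ∎

## 8. Proofs of Theorems A, B and D

### Proof of Theorem A

Use Lemma 2 and the hypothesis $J\in L^2(\Omega\times(0,\infty))$. For each integer $i\ge1$, they give a time $t_i\in(i,2i)$ at which (1.4) holds and

$$\|\Delta u(t_i)\|^2+i\,\|J(t_i)\|^2\le C.$$

By Lemma 3(a), a subsequence of $u(t_i)$ converges in $H^1$ to an equilibrium $\psi$. Take $\varepsilon,\theta,C_*$ from Proposition 9. Choose $i$ such that $D=\int_{t_i}^\infty\|J\|^2\le1$ and

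$$\|u(t_i)-\psi\|_*+C_*D^\theta<\varepsilon .$$

Suppose $\|u(t)-\psi\|_*$ reaches $\varepsilon$ at a first time after $t_i$. Then (1.5) and (7.2), applied to $u(t_i+\cdot)$, contradict this choice of $i$. So (7.1) holds for $u(t_i+\cdot)$ for all times, and Proposition 9 gives conclusions 1 and 2.

For conclusion 3, let $n<2$. We claim there is $\varepsilon_*=\varepsilon_*(\Omega,m,\Psi,M)>0$ with the following property: if $t\ge2$ and $\int_{t-1}^t\|J\|^2\le\varepsilon_*$, then $u(t)$ is smooth and $|u(t)|\le1-\delta_M$.

Otherwise there are counterexamples $(u_i,J_i,t_i)$ with $\int_{t_i-1}^{t_i}\|J_i\|^2\to0$. Since $\Phi$ is bounded, Lemma 2 applies uniformly from time $t_i-1$. It gives $s_i\in(t_i-1,t_i)$ at which (1.4) holds, $u_i(s_i)$ is bounded in $H^2$, and $\|J_i(s_i)\|\to0$.

By Lemma 3(a) and (1.5), a subsequence satisfies $\sup_{[t_i-1,t_i]}\|u_i-\psi\|_*\to0$ for some equilibrium $\psi$. This contradicts Proposition 7, and the claim follows.

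By Fubini's theorem and Chebyshev's inequality, the times $t\ge2$ with $\int_{t-1}^t\|J\|^2>\varepsilon_*$ have measure at most $\varepsilon_*^{-1}\int_0^\infty\|J\|^2$. ∎

### Proof of Theorem B

*The minimizer is an equilibrium.* For large $\Lambda$, the functional $E_\Lambda(v)=E(v)+\Lambda\|v-\psi\|^2$ is convex. So $\psi$ minimizes it on all of $\mathcal V_M$.

The minimal value is a finite convex function of the prescribed mean, so it has a subgradient at $M$. Thus, for some $\lambda$, the function $\psi$ minimizes $E_\Lambda(v)-\lambda\int v$ among all $v\in H^1$ with $|v|\le1$.

By (H2), for small $\delta$, truncation at $\pm(1-\delta)$ strictly lowers this functional unless $|\psi|\le1-\delta$. The Euler–Lagrange equation and elliptic regularity now show that $\psi$ is an equilibrium.

*Stability.* We use the following observation:

$$v_i\in\mathcal V_M,\quad\|v_i-\psi\|_*\to0,\quad\limsup E(v_i)\le E(\psi)\quad\Longrightarrow\quad v_i\to\psi\ \text{ in }H^1.\tag{8.1}$$

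Indeed, $v_i\rightharpoonup\psi$ in $H^1$ and $\int\Psi(v_i)\to\int\Psi(\psi)$, so $\|\nabla v_i\|\to\|\nabla\psi\|$.

By (8.1) and local minimality, we may decrease $\varepsilon$ in Proposition 9 so that $E(v)\ge E(\psi)$ whenever $v\in\mathcal V_M$ and $\|v-\psi\|_*\le\varepsilon$.

Put $D=(\max m)\,|E(u_0)-E(\psi)|$, which tends to zero with $\epsilon'$. As long as $\|u-\psi\|_*\le\varepsilon$ on $[0,t]$, inequality (1.6) gives $D_t\le D$. Then (1.5) and (7.2) give

$$\|u(t)-\psi\|_*\le\epsilon'+C_*D^\theta.$$

For small $\epsilon'$ the right side is less than $\varepsilon$, so this bound holds for all $t$.

Since $E(u(t))\le E(u_0)$, observation (8.1) turns it into the asserted uniform $H^1$ bound. Proposition 9 gives the remaining conclusions. ∎

### Proof of Theorem D

By continuity in $L^2$ and time translation, it suffices to prove that $u=v$ for a short time. Choose $\delta\in(0,\frac12)$ with $|v|\le1-2\delta$. For $x_0\in\overline\Omega$ put $\ell=u_0(x_0)$ and

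$$A(r,t)=\sup_{s\le t}\int_{B_r(x_0)}|\tilde u(s)-\ell|^2.$$

The function $u_0$ is Lipschitz. So (4.5), with a time-independent cut-off, gives

$$A(r,t)\le Cr^{d+2}+C\,t\,r^{-4}A(2r,t).$$

Iterate this $d$ times and use $|u|\le1$. For $t\le r^4$ and $2^dr\le r_0$, we obtain

$$A(r,t)\le Cr^d\big(r^2+(t/r^4)^d\big).$$

With $r=Kt^{1/4}$ and $K\ge1$, this yields

$$\operatorname{avg}_{P_{t^{1/4}}(x_0,t)}|u-\ell|^2\le C\big(K^{d+2}t^{1/2}+K^{-3d}\big).$$

Fix $K$ large. Theorem C then gives $|u|\le1-\delta$ on $\overline\Omega\times[0,t_*]$ for some $t_*>0$.

By (6.1), $w=u-v$ lies in $L^2(0,t_*;H^3)$. The difference of the two fluxes is $m(u)\nabla\Delta w+O(|w|+|\nabla w|)$. Testing the equation for $w$ with $w-\Delta w$ gives

$$\frac d{dt}\|w\|_{H^1}^2+c\|\nabla\Delta w\|^2\le C\|w\|_{H^1}^2.$$

Since $w(0)=0$, Gronwall's lemma gives $w=0$ on $[0,t_*]$. ∎

## References

* [AW] H. Abels, M. Wilke, Nonlinear Anal. 67 (2007).
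* [BBD] E. Beretta, M. Bertsch, R. Dal Passo, Arch. Rational Mech. Anal. 129 (1995).
* [CGGG] M. Conti, P. Galimberti, S. Gatti, A. Giorgini, *New results for the Cahn–Hilliard equation with non-degenerate mobility: well-posedness and longtime behavior*, arXiv:2410.22234.
* [CGGGR] M. Conti, P. Galimberti, S. Gatti, A. Giorgini, G. Ricchi, *On the dynamics of an unconstrained phase-field approximation of the Cahn–Hilliard equation*, arXiv:2611.40071.
* [CGGS] M. Conti, S. Gatti, A. Giorgini, G. Schimperna, *On the Cahn–Hilliard equation with nonlinear diffusion: the non-convex case*, preprint (2025).
* [CGR] M. Conti, A. Giorgini, G. Ricchi, *Global weak solutions to the Cahn–Hilliard equation with degenerate mobility and singular diffusion*, arXiv:2608.06371.
* [DGG] R. Dal Passo, H. Garcke, G. Grün, SIAM J. Math. Anal. 29 (1998).
* [DHP] R. Denk, M. Hieber, J. Prüss, Math. Z. 257 (2007).
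* [EG] C. M. Elliott, H. Garcke, *On the Cahn–Hilliard equation with degenerate mobility*, SIAM J. Math. Anal. 27 (1996).
* [GG] M. Giaquinta, E. Giusti, Ann. Mat. Pura Appl. 97 (1973).
* [GLW] H. Garcke, M. Lv, H. Wu, *On a thermodynamically consistent diffuse interface model for incompressible two-phase flows with unmatched densities: energy equality and Lyapunov stability*, arXiv preprint (March 2026).
* [GP] M. Grasselli, A. Poiatti, *Convergence to equilibrium of weak solutions to the Cahn–Hilliard equation with non-degenerate mobility and singular potential*, arXiv:2510.17296.
* [LMS] S. Lisini, D. Matthes, G. Savaré, J. Differential Equations 253 (2012).
* [LP] S.-O. Londen, H. Petzeltová, *Convergence of solutions of a non-local phase-field system*, Discrete Contin. Dyn. Syst. Ser. S 4 (2011).
* [LV] P.-L. Lions, C. Villani, C. R. Acad. Sci. Paris Sér. I 321 (1995).
* [RH] P. Rybka, K.-H. Hoffmann, Comm. Partial Differential Equations 24 (1999).
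* [S] J. Simon, *Compact sets in the space $L^p(0,T;B)$*, Ann. Mat. Pura Appl. 146 (1987).
* [Se] R. Seeley, *Interpolation in $L^p$ with boundary conditions*, Studia Math. 44 (1972).
* [Si] L. Simon, Ann. of Math. 118 (1983).
* [So] V. A. Solonnikov, Proc. Steklov Inst. Math. 83 (1965).
* [SZ] G. Schimperna, S. Zelik, Trans. Amer. Math. Soc. 365 (2013).
* [Y] J. Yin, J. Differential Equations 97 (1992).
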